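\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\title{Singular values on the boundaries of Siegel disks\\ of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{We show that a cycle of unbounded Siegel disks of an entire function with bounded singular set has a singular value on its boundary. This settles, for the whole Eremenko--Lyubich class, a question that Herman, Baker and Rippon asked for exponential maps. We also show that an arbitrary holomorphic map is injective on the boundary of a relatively compact Siegel disk, provided that this boundary contains no critical point. It follows that a cycle of bounded Siegel disks of any entire function has a critical point on its boundary when the rotation number satisfies Herman's condition.}
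\end{abstract}

\section{Introduction}

Let $f:\C\to\C$ be a nonlinear entire function. A \emph{Siegel disk} of $f$ is a periodic component $\Delta$ of the Fatou set, of period $p$ say, on which $f^p$ is conformally conjugate to an irrational rotation
\[
\zeta\mapsto e^{2\pi i\theta}\zeta
\]
of the unit disk $\D$. The number $\theta$ is its \emph{rotation number}. The set $S(f)$ of \emph{singular values} is the closure in $\C$ of the set of critical and asymptotic values, and $f$ is a covering over $\C\setminus S(f)$. The transcendental functions for which $S(f)$ is bounded form the \emph{Eremenko--Lyubich class}.

It is classical that $\partial\Delta$ lies in the closure of the orbits of the singular values. It need not contain a singular value, by examples of Ghys and Herman (see \cite{CR}), but two conditions are expected to force one onto the boundary. The first is geometric: $\Delta$ is unbounded. The second is arithmetic: $\theta$ belongs to the set $\HH$ of irrational numbers such that every analytic circle diffeomorphism with that rotation number is analytically conjugate to a rotation. The set $\HH$ contains all Diophantine numbers, and was determined by Yoccoz \cite{Yo}.

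Herman, Baker and Rippon asked whether the first condition suffices for exponential maps (Problem 2.86 in \cite{BH}), and Rempe showed that it does \cite{Re1}. In \cite{Re2} he took up the question for the Eremenko--Lyubich class, and answered it when all singular values lie in the Julia set. Our first result removes this assumption.

\begin{thmA}
Let $f$ be an entire function such that $S(f)$ is bounded, and let $\Delta$ be an unbounded Siegel disk of $f$. Then some disk in the cycle of $\Delta$ has a singular value on its boundary.
\end{thmA}

The difficulty is that $\ov\Delta$ might separate the plane, as in the Lakes of Wada, with singular values hidden in different complementary components. The inverse of $f|_\Delta$ could then follow different branches of $f^{-1}$ on different approaches to the same boundary point.

Our second result concerns bounded disks, and is local. If $f$ is holomorphic on an open set $O\subset\C$, we call Siegel disk any maximal subdomain of $O$ on which $f$ is conformally conjugate to an irrational rotation of $\D$.

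\begin{thmB}
Let $f$ be holomorphic on $O$, and let $\Delta$ be a Siegel disk which is relatively compact in $O$. Suppose that $\partial\Delta$ contains no critical point. Then $f$ is injective in a neighborhood of $\ov\Delta$, the set $\C\setminus\ov\Delta$ is connected, and the rotation number does not belong to $\HH$.
\end{thmB}

The last conclusion was obtained by Ghys when $\partial\Delta$ is a Jordan curve \cite{Gh}, and by Herman when $f$ is injective on $\partial\Delta$ or is a unicritical polynomial \cite{H}. For general polynomials injectivity was announced by Rogers \cite{Ro1}, but the later paper \cite{Ro2} leaves open the case of a Lakes of Wada boundary. Ch\'eritat and Roesch treated polynomials with two critical values \cite{CR}. Benini and Fagella extended their method to some entire functions, such as those of finite order having two singular values with bounded orbits \cite{BF}. For arbitrary holomorphic maps the best result known to us is due to Graczyk and \'Swi\k{a}tek \cite{GS}, who exclude the rotation numbers of bounded type; these form a set of measure zero, while $\HH$ has full measure. Renormalization gives much finer information for polynomials (see \cite{DL}, \cite{DLZ}). In Theorem B, however, $\partial\Delta$ can be a pseudo-circle \cite{Ch}, so the theorem cannot be reduced to that of Ghys.

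Combining the two theorems we obtain the following.

\begin{corC}
Let $\Delta$ be a Siegel disk of an entire function $f$, with rotation number in $\HH$. If $\Delta$ is bounded, then some disk in its cycle has a critical point on its boundary. If $S(f)$ is bounded, then some disk in its cycle has a singular value on its boundary.
\end{corC}

Two steps of the proofs have analogues in the work of Benini and Lyubich on landing of rays \cite{BL}. They pull back a long curve by cutting it into pieces so small that each fits in the domain of a local inverse branch, and they deduce finiteness from the fact that one and the same map is both expanding and invertible (Theorem 2.5 and Lemma 2.6 in \cite{BL}). Our two steps concern crosscuts of the exterior of an invariant curve in $\Delta$, with extremal width in place of cardinality. Comparing wide families of arcs with their pullbacks is an idea of Kahn \cite{K}, used for Siegel disks in \cite{DL}. We also use Ye's hyperbolic area method (see \cite{Ye}), in the local form given to it by Prochorov, Rempe and Waterman \cite{PRW}.

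The article is organized as follows. In Section~\ref{S2} we prove an extension theorem for the inverse of the rotation, on which both results rest. In Section~\ref{S3} we apply it to relatively compact rotation domains and prove Theorem B. In Section~\ref{S4} we prove Theorem A and Corollary C, and comment on meromorphic functions and Herman rings.

Distances, diameters and balls $B(z,t)$ are spherical unless otherwise stated, and the sphere $\Ch$ has area $4\pi$. The \emph{width} of a family of curves is the infimum of the areas of the Borel conformal metrics in which all of its curves have length at least $1$.

\section{Extension of the inverse rotation to the boundary}\label{S2}

\subsection{Statement of the theorem and first reductions}

Let $O\subset\Ch$ be open and let $f:O\to\Ch$ be holomorphic. A \emph{rotation annulus} is a set $A=\varphi(\{r_0<|\zeta|<1\})\subset O$, where $\varphi$ is univalent and $f(\varphi(\zeta))=\varphi(e^{2\pi i\theta}\zeta)$ with $\theta$ irrational. We put $g:=(f|_A)^{-1}$.

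The invariant analytic curve $\gamma_r:=\varphi(\{|\zeta|=r\})$ bounds two Jordan domains. We denote by $D_r$ the one containing the curves $\gamma_s$ with $s<r$, and by $W_r$ the other one. Let
\[
D:=\bigcup_{r<1}D_r,\qquad X:=\partial D .
\]
If $A$ is a Siegel disk $\Delta$ with its center removed, then $D=\Delta$. Any neighborhood of $X$ contains $D\setminus D_r$ for $r$ close to $1$, and the points of $D$ close to $X$ lie on curves $\gamma_r$ with $r$ close to $1$.

The components of $\Ch\setminus\ov D$ are called \emph{lakes}; they are simply connected. If $b$ belongs to a lake $\Lambda$, then by Carath\'eodory's kernel theorem the Riemann maps of $W_r$ normalized at $b$ converge, as $r\to1$, to the Riemann map of $\Lambda$.

An \emph{inverse branch} on a domain $V$ is a holomorphic map $G:V\to O$ with $f\circ G=\id$. Since $f$ is injective on the open set $G(V)$, a continuous lift under $f$ of a path or of a connected set in $V$ is given by $G$ as soon as it agrees with $G$ at one point. We refer to this as uniqueness of lifts.

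A point $w\in X$ is \emph{regular} if there is a ball $U$ centered at $w$ such that, for every $y\in U\cap A$, the germ of $g$ at $y$ extends to an inverse branch $g_y$ on $U$. A priori $g_y$ depends on $y$, and infinitely many branches may occur.

\begin{thm}[Extension of the inverse rotation]\label{extension}
Let $Z=\emptyset$ or $Z=\{\infty\}$. In the second case assume that $\infty\in X\setminus O$ and that $f$ is a covering over a punctured neighborhood of $\infty$. Suppose that all points of $X\setminus Z$ are regular. Then every $w\in X\setminus Z$ has a neighborhood $U$ carrying an inverse branch which equals $g$ on $U\cap D$.
\end{thm}

We assume these hypotheses for the rest of the section. By compactness there are finitely many balls $U_j$, which we call \emph{charts}, and smaller concentric closed balls $U_j'$ whose interiors cover $X$, such that $U_j\cap D\subset A$ and
\begin{equation}\label{charts}
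\text{the germ of $g$ at any $y\in U_j\cap D$ continues along every path in $U_j\setminus Z$.}
\end{equation}
Here and below, continuation means continuation as an inverse branch. Fix a small $\eps>0$ such that, for $r$ close to $1$, each ball $B(y,10\eps)$ with $y\in\gamma_r$ lies in some $U_j'$. By the Monodromy Theorem, for such $y$,
\begin{equation}\label{local}
\begin{gathered}
\text{the germ of $g$ at $y$ extends to an inverse branch on every}\\
\text{simply connected domain $V$ with $y\in V\subset B(y,10\eps)\setminus Z$.}
\end{gathered}
\end{equation}
Fix also a triangulation of the sphere by geodesic triangles of diameter less than $\eps$. As $X$ is nowhere dense, we can assume that no vertex lies on $X$. Let $P_0$ be the set of vertices which lie in lakes.

\subsection{A finite invariant family of lakes}

We call a lake $\Lambda$ \emph{tame} if
\begin{itemize}
\item[(T1)] $\Lambda\subset O$;
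\item[(T2)] $f$ is injective on $\Lambda$;
\item[(T3)] $f(\Lambda)\cap D=\emptyset$;
\item[(T4)] for each $x\in\Lambda$ there is $j$ such that $f(x)\in U_j'$ and the germ of $f^{-1}$ taking $f(x)$ to $x$ continues along every path in $U_j\setminus Z$.
\end{itemize}
The image of a tame lake is open and connected, so by (T3) it is contained in a lake. The next lemma says that tame lakes do not wander. Its proof adapts the area argument of Ye, with the localization of \cite{PRW}.

\begin{lem}\label{nowander}
There is no infinite sequence of distinct tame lakes $\Lambda_n$ with $f(\Lambda_n)\subset\Lambda_{n+1}$.
\end{lem}

\begin{proof}
Fix $r_1<1$ and let $r>r_1$. Let $\eta$ be the hyperbolic metric of $W_r\setminus Z$, and $\eta_j$ that of the components of $(W_r\cap U_j)\setminus Z$, all with curvature $-1$. We first show that
\begin{equation}\label{excess}
\int_{W_r\cap U_j'}(\eta_j^2-\eta^2)\le C
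\end{equation}
with $C$ independent of $r$. Let $v:=\log(\eta_j/\eta)$, and let $d(z)$ be the $\eta$-distance from $z$ to the complement of $U_j$. By the Schwarz Lemma,
\[
0\le v\le\log\coth(d/2),
\]
and in a coordinate on $U_j$ we have $\nabla^2v=\eta_j^2-\eta^2\ge0$. Curves of bounded hyperbolic length shrink as they approach the boundary (Lemma 2.3 in \cite{BL}), so $v\to0$ at the points of $(\gamma_r\cup Z)\cap U_j$. Hence $v$, extended by zero, is subharmonic on $U_j$. Since $W_r\subset W_{r_1}$, the metric $\eta$ dominates a fixed multiple of the spherical metric. So $v$ is bounded on compact subsets of $U_j$, uniformly in $r$. If $\chi\ge0$ is a test function on $U_j$ equal to $1$ on $U_j'$, then the left side of (\ref{excess}) is at most $\int v\,\nabla^2\chi$. This proves (\ref{excess}).

Suppose now that the sequence $(\Lambda_n)$ exists. Take $x\in\Lambda_n$ and $j$ as in (T4). The inverse germ at $f(x)$ defines a holomorphic map on the universal cover of the component of $(W_r\cap U_j)\setminus Z$ containing $f(x)$. This map omits $Z$ and the invariant curve $\gamma_r$, and takes the value $x$, so its image lies in $W_r\setminus Z$. By the Schwarz Lemma, $\eta\le f^*\eta_j$ at $x$. If $a_n$ is the $\eta$-area of $\Lambda_n$, then (T2) gives
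\[
a_n\le a_{n+1}+\sum_j\int_{\Lambda_{n+1}\cap U_j'}(\eta_j^2-\eta^2).
\]
The lakes are disjoint and lie in the compact subset $\Ch\setminus D$ of $W_r$, and a cusp has finite area. Hence $\sum a_n<\infty$. Summing the inequalities and using (\ref{excess}), we find that $a_0$ is bounded independently of $r$. But $\eta$ dominates the hyperbolic metric of $W_r$, which converges on $\Lambda_0$ to the hyperbolic metric of $\Lambda_0$. The latter has infinite area, so this contradicts Fatou's Lemma.
\end{proof}

Let $\LL$ be the smallest family of lakes which contains those meeting $P_0$ and which, together with a tame lake $\Lambda$, contains the lake containing $f(\Lambda)$. By Lemma~\ref{nowander} it is finite.

For each $\Lambda\in\LL$ we choose a set $Q_\Lambda\subset\Lambda$ of one or two points. If $\Lambda$ is tame, $Q_\Lambda$ is any single point. Otherwise $Q_\Lambda$ witnesses the first of (T1)--(T4) that fails: it is a point outside $O$, a pair of points with the same image, a point mapped into $D$, or a point violating (T4). Define the finite set
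\[
P:=Z\cup P_0\cup\bigcup_{\Lambda\in\LL\text{ tame}}f(Q_\Lambda).
\]
For $\Lambda\in\LL$ choose a continuum $E_\Lambda\subset\Lambda$ containing $Q_\Lambda$ and $P\cap\Lambda$, and let $E$ be the union of these continua. Then $P\setminus Z\subset E$. Finally, fix $\delta\in(0,\eps)$ such that distinct points of $P$ are more than $6\delta$ apart.

None of these objects depends on $r$. From now on $r$ is so close to $1$ that (\ref{local}) holds, and that $D_r$ contains those vertices and those points of the sets $f(Q_\Lambda\cap O)$ which lie in $D$. We write $W=W_r$ and $\gamma=\gamma_r$.

\subsection{Pullbacks of short crosscuts}

A path is \emph{short} if its diameter is at most $2\delta$. By (\ref{charts}), a short path which starts at $y\in\gamma$ and avoids $Z$ has a unique lift under $f$ starting at $g(y)$. We call this simply its \emph{lift}.

A \emph{crosscut} is a simple arc with two distinct endpoints on $\gamma$ which otherwise lies in $W$. A crosscut $c$ avoiding $P$ is \emph{trivial} if one of the two components of $W\setminus c$, denoted by $V_c$, contains no point of $P$. Otherwise it \emph{separates} $P$.

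The domain $V_c$ may be very long even when $c$ is short. As in \cite{BL}, we pull it back one small piece at a time.

\begin{lem}[Pullback of trivial crosscuts]\label{pullback}
Let $c$ be a short trivial crosscut. Then $g$ extends from $\ov{V_c}\cap\gamma$ to a continuous map $g_c:\ov{V_c}\to O$ with $f\circ g_c=\id$. For each $z\in V_c$ there is $j$ such that $z\in U_j'$ and the germ of $g_c$ at $z$ is an inverse branch which continues along every path in $U_j\setminus Z$. The lift $g_c(c)$ is a crosscut, and $g_c(V_c)$ is a component of $W\setminus g_c(c)$.
\end{lem}

\begin{proof}
Consider the components of the sets $e\cap W$, where $e$ is an edge of the triangulation. There are finitely many of them, because $\gamma$ is analytic. As $V_c$ contains no vertex, those contained in $V_c$ are the interiors of crosscuts and are pairwise disjoint. They divide $V_c$ into finitely many Jordan domains, which we call pieces.

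An edge which meets a piece must meet $c$. So a piece lies either in a single triangle or within distance $2\eps$ of $c$, and its diameter is at most $6\eps$. Its closure avoids $Z$.

Each piece $\Pi$ has a distinguished side $c_\Pi$, which is either $c$ or the crosscut separating $\Pi$ from $c$. The rest of $\partial\Pi$ is an arc $\tau_\Pi$, made of subarcs of $\gamma$ and of distinguished sides of pieces lying farther from $c$. We extend $g$ to the closed pieces one by one, starting with those farthest from $c$. When we reach $\Pi$, the extension is already defined and continuous on $\tau_\Pi$, and is defined nowhere else on $\ov\Pi$. Let $y$ be an endpoint of $c_\Pi$. By (\ref{local}), the germ of $g$ at $y$ extends to an inverse branch on a Jordan neighborhood of $\ov\Pi$. By uniqueness of lifts this branch agrees with the previous extension on $\tau_\Pi$, so we can use it on $\ov\Pi$.

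This defines $g_c$. The claim about its germs follows from (\ref{charts}) and the choice of $\eps$. Finally $g_c$ is injective, and $g_c(z)\in\gamma$ only if $z\in\gamma$. So $g_c(c)$ is a crosscut, and $g_c(V_c)$ is a Jordan domain disjoint from $\gamma$ and bounded by $g_c(c)$ and an arc of $\gamma$.
\end{proof}

Let us call \emph{skeleton} any continuum in $W$ which contains $P$. The second part of the next lemma is the reason for our choice of $P$ and $E$.

\begin{lem}\label{skeleton}
Suppose that $\#P\ge2$. Let $\sigma$ be a short path which begins and ends on $\gamma$, otherwise lies in $W$, and avoids some skeleton. Then
\begin{itemize}
\item[(1)] the lift of $\sigma$ ends on $\gamma$;
\item[(2)] the lift of $\sigma$ is not a crosscut which avoids $E$ and separates $P$.
\end{itemize}
\end{lem}

\begin{proof}
Let $y$ be the initial point of $\sigma$ and $K$ the skeleton. By the choice of $\delta$, the continuum $K$ is not contained in $B(y,3\delta)$. So the component of $B(y,3\delta)\setminus K$ containing $\sigma$ is simply connected, and by (\ref{local}) the lift is $G\circ\sigma$ for an inverse branch $G$ on this component. If $\sigma$ is closed, (1) follows. Otherwise the trace of $\sigma$ contains a crosscut with the same endpoints. This crosscut is trivial because it avoids $K$, so (1) follows from Lemma~\ref{pullback}.

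Suppose that $\alpha=G\circ\sigma$ is a crosscut which avoids $E$ and separates $P$. Then $\sigma$ is injective, hence it is itself a short trivial crosscut. By Lemma~\ref{pullback}, $g_\sigma(V_\sigma)$ is a component of $W\setminus\alpha$, so it contains a point of $P$. This point is not in $Z$, since $Z\cap O=\emptyset$. As $\alpha$ avoids $E$, we get
\[
Q_\Lambda\subset E_\Lambda\subset g_\sigma(V_\sigma)\quad\text{for some }\Lambda\in\LL .
\]
If $\Lambda$ is tame, then $f(Q_\Lambda)\subset P\cap V_\sigma$, which is impossible. If it is not tame, we contradict the choice of $Q_\Lambda$. Indeed $g_\sigma(V_\sigma)$ lies in $O$ and is mapped injectively into $W$, and its points satisfy the condition in (T4).
\end{proof}

A lift which ends on $\gamma$, read backwards, is the lift of the reversed path. Applying (1) to a concatenation we therefore obtain the following.

\begin{cor}\label{samebranch}
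Suppose that $\#P\ge2$. Consider two paths of diameter at most $\delta$ which start on $\gamma$, otherwise lie in $W$, and end at the same point of $W$. If they avoid a common skeleton, then their lifts end at the same point.
\end{cor}

\subsection{Bounds on the width of broken crosscuts}

A crosscut of diameter at most $\delta$ which avoids $P$ is called \emph{broken} if its lift does not end on $\gamma$. This does not depend on its orientation. The main estimate of the paper is the following.

\begin{prop}[Bounded width]\label{width}
The width of the family of broken crosscuts of $W_r$ is bounded independently of $r$.
\end{prop}

By Lemma~\ref{pullback}, broken crosscuts separate $P$. So there are none if $\#P\le1$, and we assume that $k:=\#P\ge2$.

We need a flat metric on $W$, which is provided by the following theorem of Jenkins and Strebel (see Theorem 21.1 in \cite{St}). \emph{Consider a simple closed curve on a finitely punctured sphere, with at least two punctures on each side. Up to a positive factor, there is a unique nonzero integrable holomorphic quadratic differential whose noncritical horizontal trajectories are closed and homotopic to this curve. They fill a flat cylinder, whose complement in the sphere is a finite graph made of critical trajectories, zeros and punctures.}

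We apply this to the curve $\gamma$ in the double of $W\setminus P$ along $\gamma$. By uniqueness the cylinder is symmetric, so $\gamma$ is its middle circle. Let $\rho$ be the flat metric, scaled so that the cylinder has height $1$. The part of the graph in $W$ is a tree $T\supset P$, and $W\setminus T$ is a cylinder of height $1/2$. We take as vertices of $T$ its branch points and the points of $P$. The ends of $T$ are poles and hence belong to $P$, so $T$ has at most $2k$ edges.

Let $\Sigma$ be the union of the closed vertical segments joining the vertices of $T$ to $\gamma$. Each component of $\ov W\setminus\Sigma$ is a flat rectangle of height $1$, with both horizontal sides on $\gamma$ and with an edge of $T$ as its midline. The vertical segments of these rectangles are crosscuts, which we call \emph{leaves}. A leaf crosses $T$ exactly once, so it separates $P$. We measure sets of leaves by horizontal length. The total measure is $L:=\area_\rho(W)$, which may tend to infinity with $r$. On the other hand, the set $J$ of points within $\rho$-distance $3$ of $\Sigma$ satisfies $\area_\rho(J)\le12k$.

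The tree $T$ is a skeleton. We get other skeletons by replacing the midline of a rectangle with a path which runs along its vertical sides and close to one of its horizontal sides. This shows that
\begin{equation}\label{push}
\begin{gathered}
\text{a compact subset of a rectangle which misses}\\
\text{one of its horizontal sides avoids some skeleton.}
\end{gathered}
\end{equation}

The idea of the proof is that the image of a leaf must cross a rectangle, and must do so twice if it meets $\gamma$ on the way. Since $f$ is invertible on $\gamma$, there is only enough area for a bounded measure of leaves to be expanded in this way. The images of the other leaves then leave little room for broken crosscuts.

\begin{proof}[Proof of Proposition~\ref{width}]
Let $\rho^*$ be the maximum of $\rho$ and of $2/\delta$ times the spherical metric. A path of $\rho^*$-length at most $2$ has spherical length at most $\delta$. The $\rho^*$-area of any set exceeds its $\rho$-area by at most $C_0:=16\pi/\delta^2$.

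\smallskip\noindent\emph{Step 1: initial segments.}
Let $\alpha:[0,1]\to\ov W$ be an oriented leaf which avoids $E$, parametrized by $\rho$-length. Let $t=t(\alpha)>0$ be the supremum of those $s<1$ such that $\alpha([0,s])\subset O$, that $f(\alpha((0,s]))\subset W\setminus P$, and that $f\circ\alpha|_{[0,s]}$ has $\rho^*$-length less than $2$. The path $f\circ\alpha|_{[0,t)}$ has finite spherical length, so it extends to a path $\sigma_\alpha$ on $[0,t]$. Let $\ell(\alpha)\le2$ be its $\rho^*$-length.

If $\sigma_\alpha(t)\notin P$, then $\sigma_\alpha$ has a lift, which must be $\alpha|_{[0,t]}$; in particular $\alpha(t)\in O$. By maximality of $t$ we therefore have
\begin{equation}\label{three}
\sigma_\alpha(t)\in P,\qquad\text{or}\qquad\ell(\alpha)=2,\qquad\text{or}\qquad\sigma_\alpha(t)\in\gamma .
\end{equation}
In the last case $\sigma_\alpha$ meets every skeleton. Indeed, otherwise Lemma~\ref{skeleton}(1) gives $t=1$, so that the lift is the whole leaf, contrary to Lemma~\ref{skeleton}(2). In particular $\sigma_\alpha$ then meets $T$, and $\ell(\alpha)\ge1$. In all three cases $\ell(\alpha)\ge1/2$.

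Let $\|f'\|$ be the norm of the derivative from the metric $\rho$ to the metric $\rho^*$. If the image of $\alpha|_{[0,s]}$ has $\rho^*$-length $\ell$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\int_0^s\|f'(\alpha(u))\|^2\,du\ge\frac{\ell^2}{s}.
\end{equation}
Integrating the left side over a set of oriented leaves, we get the $\rho^*$-area covered by the images of these segments, counted with multiplicity.

\smallskip\noindent\emph{Step 2: discarded leaves.}
We first discard the leaves which meet $E$. Their spherical length is at least $d:=\dist(E,\ov D)>0$, so by Cauchy--Schwarz their measure is at most $4\pi/d^2$.

Next we discard the remaining leaves for which, in one of the two orientations, $\sigma_\alpha$ starts within $\rho$-distance $2$ of $\Sigma$. For such an orientation consider the open initial segment of $\alpha$ whose image has $\rho^*$-length $1/2$. This image lies in $J\setminus T$. By Corollary~\ref{samebranch}, $f$ is injective on the union of these segments, and a point lies on at most two oriented leaves. By (\ref{CS}), the measure of these leaves is at most $8(12k+C_0)$.

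So the discarded leaves have measure at most a constant $C_1$ independent of $r$. Let $\alpha$ be a retained leaf, with either orientation. Then $\sigma_\alpha$ does not reach $\Sigma\supset P$, so it stays in one rectangle, and $\ell(\alpha)\ge1$ by Step 1. If $\sigma_\alpha$ ends on $\gamma$, then by (\ref{push}) it joins the two horizontal sides of this rectangle.

\smallskip\noindent\emph{Step 3: multiplicity.}
We claim that for each $z\in W$ there are at most two pairs $(\alpha,s)$, with $\alpha$ an oriented retained leaf and $0<s<t(\alpha)$, such that $f(\alpha(s))=z$. It is enough to show that there is at most one for each horizontal side of the rectangle containing $z$.

Let $(\alpha,s)$ and $(\alpha',s')$ be two such pairs whose paths start on the same side. By (\ref{push}), the paths $\sigma_\alpha|_{[0,s]}$ and $\sigma_{\alpha'}|_{[0,s']}$ avoid a common skeleton. So $\alpha(s)=\alpha'(s')$ by Corollary~\ref{samebranch}. Hence either the pairs coincide, or $\alpha'$ is the reverse of $\alpha$. In the second case the whole of $f\circ\alpha$ is a short path avoiding that skeleton, contrary to Lemma~\ref{skeleton}(2). This proves the claim.

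\smallskip\noindent\emph{Step 4: few leaves are expanded.}
Call a retained leaf \emph{good} if $t(\alpha)=1$ and $\ell(\alpha)<2$. This does not depend on the orientation. Let $I(\alpha)$ be the integral in (\ref{CS}) with $s=t(\alpha)$, and let $\bar\alpha$ be the reverse of $\alpha$. For every retained leaf we have $I(\alpha)+I(\bar\alpha)\ge2$.

If the leaf is not good, then $I(\alpha)+I(\bar\alpha)\ge4$. This is clear from (\ref{CS}) if $\ell(\alpha)=2$ or $\ell(\bar\alpha)=2$. Otherwise, by (\ref{three}), an interior point of the leaf is mapped to $\gamma$. Then $t(\alpha)+t(\bar\alpha)\le1$, and
\[
I(\alpha)+I(\bar\alpha)\ge\frac1{t(\alpha)}+\frac1{t(\bar\alpha)}\ge4 .
\]

Let $a$ be the measure of the good leaves and $b$ that of the other retained leaves. Steps 2 and 3 give
\[
a+b\ge L-C_1,\qquad 2a+4b\le2(L+C_0).
\]
Hence $b\le C_0+C_1$ and $a\ge L-C_0-2C_1$. Let $Y$ be the union of the images of the good leaves. By Step 3 again, $2a\le2\area_{\rho^*}(Y)$. Therefore
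\begin{equation}\label{gap}
\area_\rho(W\setminus Y)\le\area_{\rho^*}(W\setminus Y)\le L+C_0-a\le2(C_0+C_1).
\end{equation}

\smallskip\noindent\emph{Step 5: broken crosscuts.}
Let $c$ be a broken crosscut. It meets every skeleton, so its $\rho$-length is at least $1$. If $c$ meets $\Sigma$, then it has length at least $1$ inside $J$.

Otherwise $c$ lies in one rectangle, and by (\ref{push}) it joins the two horizontal sides. We claim that its interior avoids $Y$. Suppose that an interior point $z$ of $c$ equals $f(\alpha(s))$, with $\alpha$ good. The point $z$ divides both $c$ and $\sigma_\alpha$ into two paths, one starting on each horizontal side. By (\ref{push}) and Corollary~\ref{samebranch}, the lifts of both halves of $c$ end at $\alpha(s)$. Together they form a lift of $c$ with both ends on $\gamma$, a contradiction.

Thus every broken crosscut has length at least $1$ in the metric which equals $\rho$ on $J\cup(W\setminus Y)$ and vanishes elsewhere. By (\ref{gap}), this metric has area at most $12k+2(C_0+C_1)$.
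\end{proof}

\subsection{Proof of the extension theorem}

\begin{proof}[Proof of Theorem~\ref{extension}]
Let $w\in X\setminus Z$ and let $U$ be a ball as in the definition of a regular point. We can assume that $U$ has diameter at most $\delta$, and that it avoids $P$ and $\ov{D_{r_1}}$ for some $r_1$. The branch $g_y$ is a locally constant function of $y\in U\cap D$, and we have to show that it is constant near $w$.

Suppose that it is not. Then every smaller ball $U'$ centered at $w$ contains points $y,y'\in D$ with $g_y\ne g_{y'}$. Take $r$ close to $1$ such that $y,y'\in D_r$. The components of $D_r\cap U$ containing $y$ and $y'$ both reach $\partial U$. So they both meet every circle $\Gamma\subset U\setminus\ov{U'}$ centered at $w$.

The set $\Gamma\cap\ov{D_r}$ has finitely many components. The branch is constant on each of them, but it is not the same on all of them. Hence $\Gamma$ contains a crosscut of $W_r$ whose endpoints $y_1,y_2$ satisfy $g_{y_1}\ne g_{y_2}$. Its lift ends at $g_{y_1}(y_2)\neq g(y_2)$. Since $g(y_2)$ is the only preimage of $y_2$ on $\gamma_r$, this crosscut is broken.

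It follows that the width of the broken crosscuts of $W_r$ is at least the width of the family of circles, which is the modulus of $U\setminus\ov{U'}$. For $U'$ small enough this contradicts Proposition~\ref{width}.
\end{proof}

\section{Critical points on the boundaries of relatively compact rotation domains}\label{S3}

We keep the notation of Section~\ref{S2}. The following is Theorem B stated for a rotation annulus.

\begin{thm}[Boundaries without critical points]\label{compact}
Suppose that $X\subset O$ and that $X$ contains no critical point of $f$. Then
\begin{itemize}
\item[(1)] $f$ is injective in a neighborhood of $X$;
\item[(2)] there is at most one lake;
\item[(3)] if $\theta\in\HH$, then $X$ has arbitrarily small neighborhoods which $f$ maps conformally onto themselves.
\end{itemize}
\end{thm}

\subsection{Injectivity and the action on lakes}

\begin{proof}[Proof of Theorem~\ref{compact}(1)]
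Since $f$ preserves each $\gamma_r$, we have $f(X)=X$. By compactness there is $t>0$ such that, for every $x$ close enough to $X$, there is an inverse branch on $B(f(x),t)$ taking $f(x)$ to $x$. If $y\in A$ is close to $X$ then so is $g(y)$. Hence all points of $X$ are regular. By Theorem~\ref{extension} with $Z=\emptyset$, the map $g$ extends continuously to $A\cup X$, and $g\circ f=\id$ on this set by continuity. So $f$ is injective on $X$. Being locally injective, it is injective in a neighborhood $N_0$ of $X$.
\end{proof}

Choose $r_1$ with $D\setminus D_{r_1}\subset N_0$, and let $N:=N_0\cap W_{r_1}\cap f^{-1}(W_{r_1})$. Both $N$ and $f(N)$ meet $\ov D$ in the set $\ov D\cap W_{r_1}$, which $f$ maps onto itself. So $f$ maps $N\setminus\ov D$ conformally onto $f(N)\setminus\ov D$, and $f(N\cap W_r)\subset W_r$ for $r\ge r_1$.

Let $\Lambda$ be a lake with Riemann map $\psi:\D\to\Lambda$. For $s$ close to $1$ the collar $\psi(\{s<|\zeta|<1\})$ lies in $N$, so it is mapped into a single lake $f_*\Lambda$. In the Riemann coordinates of the two lakes, $f$ is a univalent map whose modulus tends to $1$ at the unit circle. By reflection it extends to an analytic orientation preserving circle diffeomorphism. The same applies to $f^{-1}$, so $f_*$ is a permutation of the lakes.

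\begin{lem}\label{periodic}
Every lake is periodic under $f_*$.
\end{lem}

\begin{proof}
Choose the charts $U_j$ inside $f(N)$. A neighborhood of $X$ contains all but finitely many lakes, because the rest of $\Ch\setminus D$ is a compact set covered by the lakes. So all but finitely many lakes lie in $N\cap f^{-1}(\bigcup U_j')$, and these are tame. By Lemma~\ref{nowander} every forward orbit of $f_*$ is finite, and $f_*$ is a bijection.
\end{proof}

If $f_*\Lambda=\Lambda$, the circle diffeomorphism $h$ induced by $\psi^{-1}\circ f\circ\psi$ is the \emph{external map} of Ghys and Herman. The next lemma compares it with the dynamics on $\gamma_r$. Let $b=\psi(0)$, let $\psi_r:\D\to W_r$ be the Riemann maps with $\psi_r(0)=b$ which converge to $\psi$, and let $h_r$ be the circle diffeomorphism $\psi_r^{-1}\circ f\circ\psi_r$.

\begin{lem}[Convergence of external maps]\label{external}
If $f_*\Lambda=\Lambda$, then $h_r\to h$ uniformly as $r\to1$. In particular $h$ has rotation number $\pm\theta$.
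\end{lem}

\begin{proof}
It suffices to prove convergence along a subsequence of any given sequence $r\to1$. Removing a point from $N$, we can assume that $b\notin f(N)$. The compact set $M:=\Ch\setminus(N\cup D)$ meets finitely many lakes, and $W_r\setminus M\subset N$.

If $\Lambda'\ne\Lambda$ is one of these lakes, then $\psi_r^{-1}(M\cap\Lambda')$ has bounded hyperbolic diameter by the Schwarz Lemma. It leaves every compact subset of $\D$, because $\psi_r\to\psi$. Along a subsequence it therefore converges to a point of the unit circle. Let $\Xi$ be the finite set of these points. Choose $s<1$ such that $\{|\zeta|<s\}$ contains $\psi^{-1}(M\cap\Lambda)$, and hence also $\psi_r^{-1}(M\cap\Lambda)$ for $r$ close to $1$.

The maps $\psi_r^{-1}\circ f\circ\psi_r$, extended by reflection, are eventually defined on each compact subset of the domain $\{s<|\zeta|<1/s\}\setminus\Xi$. They are univalent and omit $0$ and $\infty$, so they form a normal family. They converge to $\psi^{-1}\circ f\circ\psi$ on $\{s<|\zeta|<1\}$. By Vitali's Theorem, $h_r\to h$ on $\partial\D\setminus\Xi$. For orientation preserving circle homeomorphisms, convergence on a dense set to such a homeomorphism is uniform. The last claim follows from the continuity of the rotation number.
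\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem~\ref{compact}(2) and (3)]
Suppose that there are two distinct lakes $\Lambda_1,\Lambda_2$, and choose $b_i\in\Lambda_i$. By Lemma~\ref{periodic}, after replacing $f$ with an iterate we can assume that both are fixed by $f_*$. Let $\mu_r$ be the invariant probability measure on $\gamma_r$.

The perpendicular bisector of the hyperbolic geodesic from $b_1$ to $b_2$ in $W_r$ divides $\gamma_r$ into two arcs. The length of this geodesic tends to infinity. So in the Riemann coordinate centered at $b_1$, the arc on the side of $b_2$ has length tending to $0$. By Lemma~\ref{external}, in this coordinate every weak limit of the measures $\mu_r$ is invariant under a homeomorphism with irrational rotation number, and hence has no atoms. Therefore the $\mu_r$-measure of this arc tends to $0$. By symmetry the same holds for the other arc, which is absurd. This proves (2).

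Part (3) now follows by the argument of Ghys and Herman. If there is no lake, the domains $W_r$ are the required neighborhoods. Otherwise the only lake $\Lambda$ is fixed by $f_*$, and its external map has rotation number $\pm\theta\in\HH$. So it is analytically conjugate to a rotation, and the conjugacy extends to a neighborhood of the circle. Hence $\Lambda$ has arbitrarily thin invariant collars $\Omega$, each of which is the complement in $\Lambda$ of a closed Jordan disk. The sets $(\ov D\cap W_r)\cup\Omega$ are then invariant neighborhoods of $X$.
\end{proof}

\begin{proof}[Proof of Theorem B]
We apply Theorem~\ref{compact} with $D=\Delta$. The map $f$ is injective on each of the invariant sets $\Delta$ and $\partial\Delta$, and has no critical point on them. So it is injective near $\ov\Delta$. There is a lake containing $\infty$, and by (2) it is the only one. If $\theta\in\HH$ and $\Omega$ is a thin invariant collar as above, then $\ov\Delta\cup\Omega$ is a Jordan domain in $O$. On it $f$ is a conformal automorphism fixing the center of $\Delta$, and hence is conjugate to a rotation. This contradicts the maximality of $\Delta$.
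\end{proof}

\section{Unbounded Siegel disks of functions with bounded singular set}\label{S4}

\subsection{Proof of Theorem A and Corollary C}

Let $f$ be an entire function with $S(f)$ bounded, and let $\Delta$ be a Siegel disk of period $p$. We write $\Delta_i=f^i(\Delta)$, with indices modulo $p$, and denote by $X_i$ the boundary of $\Delta_i$ in $\Ch$. We will use the following result (Theorem 1 in \cite{Re2}).

\begin{thm}[Rempe]\label{rempe}
Let $F$ be an entire function with $S(F)$ bounded, and let $\Delta$ be an invariant Siegel disk of $F$. If $F:\partial\Delta\to\partial\Delta$ is a homeomorphism, the boundary being taken in $\C$, then $\Delta$ is bounded.
\end{thm}

Even if no $X_i$ meets $S(f)$, the set $X_0$ may contain singular values of $f^p$. The next lemma shows that they do not affect the branches we need.

\begin{lem}\label{cycle}
If no $X_i$ meets $S(f)$, then every point $w\in X_0\setminus\{\infty\}$ is regular for $f^p$.
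\end{lem}

\begin{proof}
Let $d>0$ be the distance between the compact sets $S(f)$ and $\bigcup X_i$. Let $G_j$ be the inverse of the conformal map $f^j:\Delta_{-j}\to\Delta_0$. We show by induction on $j\le p$ that there is a ball $U\subset\C$ centered at $w$ such that, for all $y\in U\cap\Delta_0$, the germ of $G_j$ at $y$ extends to an inverse branch $G_{j,y}$ of $f^j$ on $U$. This is clear for $j=0$.

Suppose that it holds for $j$. Distinct inverse branches of $f^j$ on $U$ have disjoint images, so by Montel's Theorem they form an equicontinuous family. After shrinking $U$, each set $G_{j,y}(U)$ has diameter less than $d/2$, and its point $G_j(y)$ is within $d/2$ of $X_{-j}$. So $G_{j,y}(U)$ is a simply connected subdomain of $\C\setminus S(f)$. Every germ of $f^{-1}$ extends to such a domain, which gives the claim for $j+1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $\Delta$ is unbounded and that no $X_i$ meets $S(f)$. Let $F:=f^p$. Its singular set is contained in $\bigcup_{0\le j<p}f^j(S(f))$, which is compact. So $F$ is a covering over a punctured neighborhood of $\infty$. By Lemma~\ref{cycle}, Theorem~\ref{extension} applies to $F$ with $O=\C$ and $Z=\{\infty\}$.

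Hence $g=(F|_\Delta)^{-1}$ extends to a continuous map of the closure of $\Delta$ in $\C$ into itself. The identities $F\circ g=\id$ and $g\circ F=\id$ persist by continuity. So $F:\partial\Delta\to\partial\Delta$ is a homeomorphism, and $\Delta$ is bounded by Theorem~\ref{rempe}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary C]
Let $f$ be any entire function. If $\Delta$ is bounded, then Theorem B applied to $f^p$ gives a critical point of $f^p$ on $\partial\Delta$. One of its iterates is a critical point of $f$ on some $\partial\Delta_i$, and the corresponding critical value lies on $\partial\Delta_{i+1}$. If $\Delta$ is unbounded and $S(f)$ is bounded, we use Theorem A.
\end{proof}

\subsection{A remark about meromorphic functions and Herman rings}

Theorems~\ref{extension} and~\ref{compact} involve only one end of a rotation domain. For instance, Theorem~\ref{compact} applies to the return map on each boundary component of a Siegel disk or a Herman ring of a rational map. They also apply to transcendental meromorphic functions, provided that singular values are taken in $\Ch$. For Siegel disks of functions with two singular values, the first conclusion below was studied by Cui and Nie \cite{CN}.

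\begin{cor}\label{mero}
Let $f:\C\to\Ch$ be transcendental meromorphic. Let $X_0$ be a boundary component in $\Ch$ of a Siegel disk or a Herman ring of period $p$, and let $X_1,\dots,X_{p-1}$ be the corresponding boundary components along the cycle. If no $X_i$ contains a singular value, finite or not, then $X_0$ is bounded and the rotation number does not belong to $\HH$.
\end{cor}

\begin{proof}
Let $O\subset\C$ be the domain of $f^p$, and choose a rotation annulus with $X=X_0$. The proof of Lemma~\ref{cycle} shows that every point of $X$ is regular, including $\infty$ if it lies on $X$. By Theorem~\ref{extension} with $Z=\emptyset$, the map $g$ extends continuously to $\ov D\setminus D_r$, and the extension is locally an inverse branch. Its image is compact and contains $D\setminus D_r$, so it contains $X$. Hence $X\subset O$, and $X$ contains no critical point of $f^p$. If $\theta\in\HH$, then Theorem~\ref{compact}(3) and Montel's Theorem put $X$ in the Fatou set, a contradiction.
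\end{proof}

For a transcendental entire function $\infty$ is always a singular value in this sense, so Corollary~\ref{mero} does not contain Theorem A. Our arguments say nothing about unbounded Siegel disks of entire functions whose singular set is unbounded.

\end{document}
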